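\documentclass[aps,pre,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Tails of the Ground-State Energy Distribution in the Sherrington-Kirkpatrick Spin Glass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Sherrington-Kirkpatrick spin glass with $\pm J$ bonds, we count the instances whose ground-state energy per spin exceeds the Parisi value by at least $\delta$. Their fraction is $\exp[-\Theta(N^2\delta^{12/5})]$, for every fixed $\delta$ from the typical instances to the antiferromagnet. This proves, at zero temperature, the speed $N^2$ and the exponent $12/5$ predicted by Parisi and Rizzo. The proof uses the recent theorem that replica symmetry is fully broken. We also extend the law $\exp[-\Theta(N\delta^{6/5})]$ for the opposite tail from Gaussian to $\pm J$ bonds, and we bound the variance of the total ground-state energy by $O(N^{4/5})$. No Gaussian or generalized Gumbel distribution has these two tails.
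\end{abstract}
\maketitle

The Sherrington-Kirkpatrick (SK) model~\cite{SK} is the standard mean-field description of a frustrated magnet and a test case for random optimization. Its $N$ spins $\sigma_i=\pm1$ interact through
\begin{equation}
H(\sigma)=\frac1{\sqrt N}\sum_{i<j}J_{ij}\sigma_i\sigma_j .
\end{equation}
Unless stated otherwise, the bonds $J_{ij}=J_{ji}=\pm1$ are independent and unbiased. Reversing one spin together with all of its bonds is a gauge transformation, which preserves both the energy and the ensemble. An instance with $B$ violated bonds in its ground state has energy $E_0=Ne_0=[2B-\binom N2]/\sqrt N$. The distribution of $e_0$ is therefore equivalent to the count $n_B(N)$ of gauge classes with $B$ violations. As $N\to\infty$, it concentrates at the Parisi value $-e_*\approx-0.763$~\cite{AC,Lind}.

Around that value, numerical studies find a markedly skewed distribution, often fitted by a generalized Gumbel density~\cite{Num},
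\begin{equation}
g_m(x)\propto\exp\{m(x-e^x)\},\qquad m\ge1 .
\label{gumbel}
\end{equation}
Boettcher and Kott~\cite{BK} enumerated $n_B(N)$ for $N\le9$. By an approximate counting argument they arrived at Eq.~(\ref{gumbel}) with $m\sim\ln N$, and with a width that corresponds to $\Var E_0\sim N/\ln N$. Replica calculations by Parisi and Rizzo instead predict two very different tails: $\exp(-cN\delta^{6/5})$ for an energy density lower than typical by $\delta$~\cite{PR1}, and $\exp(-cN^2\delta^{12/5})$ for one that is higher~\cite{PR2}.

For Gaussian bonds, the first prediction is now a theorem. The large deviations toward low energy were determined in Ref.~\cite{CGKLM}, and Aronow and Lopatto~\cite{AL} proved the exponent $6/5$ along with $cN^{4/15}\le\Var E_0\le CN^{7/15}$. At each fixed positive temperature in the glass phase, a free-energy variance of order $N^{1/3}$ and a limit law have been announced~\cite{OAI}. The high-energy tail is much less understood. Combining Ref.~\cite{AL} with the inequality of Paouris and Valettas~\cite{PV} bounds it by $\exp(-cN^{23/15}\delta^2)$ for Gaussian bonds. The speed $N^2$ is known for spherical spins~\cite{HS}. For Ising spins, we know of no proof of either the speed or the exponent.

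In this paper we prove both. {\it There are absolute constants $0<c<C$ such that, for every $0<\delta<e_*$ and all $N\ge N_0(\delta)$,}
\begin{equation}
e^{-CN^2\delta^{12/5}}\le\Pb(e_0\ge-e_*+\delta)\le e^{-cN^2\delta^{12/5}} .
\label{main}
\end{equation}
This probability is $2^{-\binom{N-1}2}\sum n_B(N)$, summed over $2B\ge\binom N2-(e_*-\delta)N^{3/2}$. For small $\delta$, Eq.~(\ref{main}) also holds for Gaussian bonds. To complete the picture for $\pm J$ bonds, we deduce from Ref.~\cite{AL} that, for small fixed $\delta$ and large $N$,
\begin{equation}
e^{-CN\delta^{6/5}}\le\Pb(e_0\le-e_*-\delta)\le e^{-cN\delta^{6/5}},\qquad \Var E_0\le CN^{4/5}.
\label{second}
\end{equation}

The following heuristic picture guides the proof. About $N\eps^3$ eigenvalues of the bond matrix lie within $\eps^2$ of its spectral edge, and moving them inward by $\eps^2$ has probability $\exp(-cN^2\eps^6)$. A ground state has weight $\eps^{1/2}$ on the corresponding eigenvectors, so $\delta\sim\eps^{5/2}$. For the upper bound in Eq.~(\ref{main}), we build random trial states that no cheaper change of the ensemble can spoil. For the lower bound, we move the edge by resampling a few bonds and show that {\it every} state is then too high in energy.

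We first fix notation. By the symmetry $J\to-J$, the energy $-E_0$ has the law of $M=\max_\sigma H(\sigma)\ge0$, with which we work. Let $W=J/\sqrt N$, with zero diagonal, so that $H=\sigma^TW\sigma/2$. We write $\|\cdot\|_F$ for the Frobenius norm and $\rho$ for the semicircle law on $[-2,2]$. The orthonormal polynomials of $\rho$ are $U_0=1$, $U_1=x$, $U_{k+1}=xU_k-U_{k-1}$. The relative entropy of an ensemble $Q$ with respect to $\Pb$ is $\mathcal K(Q)$. Constants $c,C>0$ are absolute and may change from line to line, and $o(\cdot)$ refers to $N\to\infty$ with all other parameters fixed.

Three standard tools will recur.

(i) Outside an event of superpolynomially small probability, $\|W\|\le3$, and for fixed nonreal $\zeta$ all diagonal entries of $(W-\zeta)^{-1}$ are within $o(1)$ of $\int d\rho/(x-\zeta)$~\cite{AGZ,EY}. We discard this event in averages of polynomially bounded quantities.

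(ii) Suppose a set of instances has probability at least $1/2$. For fixed $\eta>0$, all but a fraction $e^{-c\eta^2N^2}$ of instances can be brought into that set by changing at most $\eta N^2$ bonds~\cite{Marton}. Such a change moves $W$ by at most $C\sqrt{\eta N}$ in Frobenius norm.

(iii) Let $\Theta$ be a maximum over a set $\mathcal A$ of a minimum over a set $\mathcal B$ of affine functions of the bonds, with slopes at most $K/\sqrt N$. Consider two ensembles of independent bonds with equal means and variances and bounded absolute third moments. For any $\beta>0$, their values of $\E\Theta$ differ by at most
\begin{equation}
C\left[\beta^{-1}\ln(|\mathcal A||\mathcal B|)+\beta^2K^3\sqrt N\right].
\label{lind}
\end{equation}
This is Lindeberg's method~\cite{Lind}. Softening both extrema at inverse temperature $\beta$ costs the first term and leaves third derivatives of at most $C\beta^2(K/\sqrt N)^3$. The bonds are then replaced one at a time.

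The main input is the Parisi solution~\cite{AC},
\begin{equation}
e_*=\Phi(0,0)-\frac12\int_0^1q\gamma(q)\,dq,\qquad
\Phi_q+\tfrac12\left(\Phi_{xx}+\gamma\Phi_x^2\right)=0,\qquad\Phi(1,x)=|x|,
\end{equation}
where $\gamma\ge0$ is the nondecreasing integrable function that minimizes the first expression. Let $dX_q=\gamma\Phi_x(q,X_q)\,dq+d\omega_q$, with $X_0=0$ and $\omega$ a Brownian motion. We take the following facts from Theorem~1.3 and Sec.~3.1 of Ref.~\cite{Chen}; see also Ref.~\cite{FRSB}. The function $\gamma$ is smooth and strictly increasing on $[0,1)$. The solution $\Phi$ is even and convex in $x$, with $|\Phi_x|<1$ and with $\Phi_{xxx}\le0$ for $x>0$. Its $x$-derivatives are bounded and continuous for $q$ away from $1$. Finally, $\mu_q=\Phi_x(q,X_q)$ satisfies
\begin{equation}
\E\mu_q^2=q\qquad(0\le q<1).
\label{frsb}
\end{equation}

Put $u_q=\Phi_{xx}(q,X_q)$ and $\chi(q)=\E u_q$. It\^o's formula gives $d\mu=u\,d\omega$. Hence $\E u_q^2=1$, $\chi(0)=1$, and $\chi'=-\gamma\,\E u^2=-\gamma$. We need two further properties,
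\begin{equation}
\int_0^1\chi\,dq=e_*,\qquad cq^2\le1-\chi(q)\le Cq^2 .
\label{chi}
\end{equation}
The first is known~\cite{IAMP}. It follows by letting $q\to1$ in
\[
\E[\Phi(q,X_q)-X_q\mu_q]=\Phi(0,0)-\int_0^q\left[\tfrac12t\gamma(t)+\chi(t)\right]dt,
\]
whose left side lies between $0$ and $\Phi(q,0)\to0$.

For the second (compare Ref.~\cite{AL}), note that $w=\Phi_{xxx}$ solves $w_q+\frac12w_{xx}+\gamma\Phi_xw_x+3\gamma\Phi_{xx}w=0$. It vanishes at $x=0$ and is nonpositive for $x>0$. It is not identically zero at $q=1/2$, since $\Phi_x$ is bounded and not constant. Hopf's boundary lemma therefore gives $\Phi_{xxxx}(0,0)<0$. Expanding $\Phi_{xx}$ in $x$ yields $1-\chi^2=\Var u_q\sim\frac12\Phi_{xxxx}(0,0)^2q^2$ as $q\to0$. Monotonicity of $\chi$ extends the bounds to all $q$. Since $\gamma$ increases, it also follows that $\gamma(q)\le Cq$ for small $q$.

We also need the effect of a weak Gaussian field. For small $r>0$, let $\psi(s)=\E\Phi(r,\omega_s)$. We claim that, for all sufficiently small $r$ and $s$,
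\begin{equation}
\psi(s)-\frac12\int_r^1q\gamma\,dq\le e_*+\frac{s-r}2+Cr^5+Cr^2(r-s)_+ .
\label{psi}
\end{equation}
Indeed, $X_q-\omega_q=\int_0^q\gamma\mu\,dt$ has root mean square $O(q^{5/2})$. At $s=r$, It\^o's formula and Eq.~(\ref{frsb}) show that the left side equals
\[
e_*+\frac12\int_0^r\gamma\,\E\left[\Phi_x(q,X_q)^2-\Phi_x(q,\omega_q)^2\right]dq=e_*+O(r^5).
\]
Next, $2\psi'(r)=\chi(r)+O(r^{5/2})$ lies in $[1-Cr^2,1]$. Moreover $4\psi''(s)=\E\Phi_{xxxx}(r,\omega_s)<0$ for small $r$ and $s$. Thus $\psi$ lies below its tangent at $r$, which proves Eq.~(\ref{psi}).

We now prove the upper bound in Eq.~(\ref{main}). It rests on the following statement about trial states. {\it For each large integer $n$, there are finitely many numbers $b_k$, independent of $N$, and a vector $\hat\sigma(J,z)\in[-1,1]^N$, depending on independent random seeds $z$, such that $A=\E_z\hat\sigma\hat\sigma^T$ satisfies}
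\begin{gather}
\E\Big\|A-\sum_kb_kU_k(W)\Big\|_F^2=o(N),\label{cov}\\
\frac{b_1}2\ge e_*-Cn^{-5/2},\qquad\sum_k\frac{b_k^2}{k+1}\le Cn .\label{bk}
\end{gather}

Let us first see why this suffices. We use a sequential coupling of Marton's type~\cite{Marton}. As in Ref.~\cite{PV}, convexity reduces the problem to a linear one. Order the bonds $e$, and let $J'$ follow any ensemble $Q$. Let $d_e$ be the mean of $J'_e$ given the earlier bonds of $J'$. The chain rule and Pinsker's inequality give $\sum_e\E d_e^2\le2\mathcal K(Q)$. We generate $J'$ from an unbiased instance $J$ by setting $J'_e=\operatorname{sgn}d_e$ with probability $|d_e|$, and $J'_e=J_e$ otherwise. Since $H$ is multilinear, its maximum over $[-1,1]^N$ is $M$. Using $\hat\sigma(J,z)$ as a trial state for $J'$ therefore gives
\begin{equation}
\E_QM\ge N^{-1/2}\sum_e\E[A_eJ'_e].
\label{trial}
\end{equation}

Let $\Pi^{(k)}_{ij}$ be the sum, over self-avoiding paths of $k$ steps from $i$ to $j$, of the product of the entries of $W$ along the path. The matrix $W\Pi^{(k)}-\Pi^{(k+1)}-\Pi^{(k-1)}$ consists of $O(1/N)\Pi^{(k-1)}$ and of terms in which the added step closes a cycle. Its mean square Frobenius norm is $O(1)$. By induction, so is that of $\Pi^{(k)}-U_k(W)$. By Eq.~(\ref{cov}), we may then replace $A_e$ in Eq.~(\ref{trial}) by $b_1W_e+R_e$, where $R_e=\sum_{k\ge2}b_k\Pi^{(k)}_e$. The error is $o(N)$, uniformly in $Q$.

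Now $\E J_eJ'_e=1-\E|d_e|$. The polynomial $R_e$ does not contain $J_e$, so $\E R_eJ'_e=\E d_eR_e^<$, where $R^<_e$ keeps only the paths whose bonds all precede $e$. Each cycle of length $k+1$ has exactly one last bond, and hence
\[
\sum_e\E(R_e^<)^2\le N\sum_{k\ge2}\frac{b_k^2}{2(k+1)} .
\]
The Cauchy-Schwarz inequality and Eq.~(\ref{bk}) yield
\begin{equation}
\frac{\E_QM}N\ge e_*-Cn^{-5/2}-\frac{C\sqrt{n\,\mathcal K(Q)}}N-o(1).
\label{stable}
\end{equation}
Take for $Q$ the ensemble conditioned on $M\le N(e_*-\delta)$. Then $\mathcal K(Q)$ is minus the logarithm of the probability in Eq.~(\ref{main}). Choosing $n$ to be a large constant times $\delta^{-2/5}$ gives $\mathcal K(Q)\ge cN^2\delta^{12/5}$, as claimed.

To construct the trial states, we adapt the incremental message passing of Montanari and of El Alaoui, Montanari, and Sellke~\cite{IAMP}. Two changes produce the exponents in Eq.~(\ref{bk}). The steps are unequal, and the Brownian bridges within the steps are supplied as seeds. Set
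\begin{equation}
a_l=n^{-7/4}\max\{1,\min(l,2n-l)\},\qquad q_l=a_1^2+\dots+a_l^2,
\end{equation}
and let $L$ be the last index with $q_L<1$. Both $q_n$ and $q_{2n}$ are of order $n^{-1/2}$. The variables
\[
Y_l=(\omega_{q_l}-\omega_{q_{l-1}})/a_l,\qquad \xi_l=(\mu_{q_l}-\mu_{q_{l-1}})/a_l
\]
form two orthonormal families. They obey $\E\xi_lY_j=\chi_l\delta_{lj}$, where $\chi_l$ is the average of $\chi$ over $[q_{l-1},q_l]$. With $F=\mu_{q_L}=\sum_la_l\xi_l\in[-1,1]$, define an operator $S$ on square-integrable variables, and the numbers $b_k$, by
\begin{equation}
SG=\sum_{l=2}^L\E[GY_l]\,\xi_{l-1},\qquad b_k=\sum_{i+j=k}\E\left[(S^iF)(S^jF)\right].
\label{shift}
\end{equation}
Thus $S\xi_l=\chi_l\xi_{l-1}$, $S\xi_1=0$, and $b_1/2=\sum_la_{l-1}a_l\chi_l$. With $a_0=\chi_{L+1}=0$, summation by parts gives
\[
\int_0^{q_L}\chi\,dq-\frac{b_1}2=\frac12\sum_{l=1}^L(a_l-a_{l-1})^2\chi_l+\frac12\sum_{l=1}^La_l^2(\chi_l-\chi_{l+1}).
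\]
The right side is at most $n^{-5/2}+n^{-3/2}(1-\chi_{2n})+n^{-7/2}$. Since $1-q_L\le n^{-7/2}$, Eq.~(\ref{chi}) gives the first inequality in Eq.~(\ref{bk}).

For the second inequality, note that $\E(S^jF)^2=\sum_{l>j}a_l^2\chi_l^2\cdots\chi_{l-j+1}^2$ and $\chi_i\le1-cq_{i-1}^2$. If $j\le2n$ and $q_l\ge4n^{-1/2}$, then $q_{l-j}\ge q_l/2$. Therefore
\[
\E(S^jF)^2\le4n^{-1/2}+\int_0^1e^{-cjq^2}dq\le C(j+1)^{-1/2}\qquad(j\le2n).
\]
Among any $2n$ consecutive indices, at least $n$ exceed $n$, and for these $\chi_i\le1-c/n$. So $S^{2n}$ contracts the span of the $\xi_l$ by a factor $e^{-c}$, and $\E(S^jF)^2\le C(j+1)^{-1/2}e^{-cj/n}$ for all $j$. Equation~(\ref{shift}) now gives $|b_k|\le C\sqrt{k+1}\,e^{-ck/n}$, which completes the proof of Eq.~(\ref{bk}).

We next smooth these variables. Each $\xi_l$ is an odd function of $Y_1,\dots,Y_l$ and the bridges, and the bridges are independent of all the $Y_j$. Let $Z$ be a standard Gaussian vector made of $Y_1$ and finitely many bridge coordinates. Approximate $\xi_l$ in mean square by a smooth odd function of $(Z,Y_2,\dots,Y_l)$, bounded together with its derivatives. Restore orthonormality by Gram-Schmidt in the order $l=1,2,\dots$. Approximate $F$ in the same way, keeping $|F|\le1$. We retain the names $\xi_l$, $F$ and the definitions in Eq.~(\ref{shift}). Since still $S^L=0$, only the $b_k$ with $k<2L$ can be nonzero, and these change arbitrarily little. Hence Eq.~(\ref{bk}) persists.

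Give each site an independent copy $z_i$ of $Z$, and iterate
\begin{equation}
x^l=\xi_l(z,y^2,\dots,y^l),\qquad y^{l+1}=Wx^l-\sum_{j=2}^l\E\Big[\frac{\partial\xi_l}{\partial Y_j}\Big]x^{j-1},
\label{amp}
\end{equation}
with the functions applied site by site. The trial state is $\hat\sigma=F(z,y^2,\dots,y^L)$.

The state evolution theorem~\cite{AMP} applies to any finite iteration of this form with smooth Lipschitz functions, for $\pm1$ or Gaussian bonds. It says that the empirical law of $(z_i,y_i^2,y_i^3,\dots)$ converges in probability, along with its second moments, to the law of $(Z,Y_2,Y_3,\dots)$. Here the $Y_l$ are centered, jointly Gaussian and independent of $Z$, with $\E Y_{l+1}Y_{j+1}=\E\xi_l\xi_j$. Our $\xi_l$ are orthonormal, so these are the $Y_l$ used above.

The iteration can be continued with further functions. If a vector $x$ has the limiting variable $G$, the theorem says that $Wx$ has the limiting variable $VG+V^*G$. Here $V$ is the isometry that assigns to each function its Gaussian variable, as in $V\xi_l=Y_{l+1}$. Gaussian integration by parts identifies the subtracted term in Eq.~(\ref{amp}) with the adjoint $V^*$, which equals $S$ on functions of $(Z,Y_2,\dots,Y_L)$. From $V^*V=1$ one finds by induction that $U_k(V+V^*)=\sum_{i+j=k}V^i(V^*)^j$. Hence
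\begin{equation}
N^{-1}\tr[AU_k(W)]=N^{-1}\E_z\,\hat\sigma^TU_k(W)\hat\sigma\to b_k .
\label{proj}
\end{equation}

To obtain Eq.~(\ref{cov}), it remains to show that $A$ is close to {\it some} polynomial in $W$. Since $\hat\sigma$ is odd in $z$, the matrix $A$ is its covariance. The Gaussian covariance identity gives
\[
A=\int_0^1\E_{z,\tilde z}\left[\nabla\hat\sigma(z)\,\nabla\hat\sigma\big(tz+\sqrt{1-t^2}\,\tilde z\big)^T\right]dt,
\]
where $\tilde z$ is an independent copy of $z$. By the chain rule, the matrix in brackets is a fixed noncommutative polynomial in $W$ and in diagonal matrices. The entries of the latter are bounded continuous functions of the iterates at each site. They depend on $J$ and on $\Omega=(t,z,\tilde z)$.

A Wigner matrix is asymptotically free from deterministic bounded diagonal matrices~\cite{AGZ}. That is, the normalized trace of any word in these matrices differs by $o(1)$, in probability, from its value for a semicircular element free from the diagonal ones. In fact this holds simultaneously for all diagonal matrices with a given bound. Among instances with $\|W\|\le3$, changing $\eta N^2$ bonds changes such a trace by $O(\sqrt\eta)$. By (ii), the instances in this set with a fixed deviation have probability exponentially small in $N^2$. A net of $e^{O(N)}$ diagonal matrices then suffices for a union bound. In particular, freeness holds for our $J$-dependent diagonal matrices.

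Expand the powers of $W$ in the $U_k$, and split each diagonal factor into a scalar and a traceless part. After repeating this as needed, the matrix in brackets becomes $g_\Omega(W)+K_\Omega$. Here $g_\Omega$ is a polynomial of bounded degree. The remainder $K_\Omega$ is a combination of words that alternate between factors $U_k(W)$, $k\ge1$, and traceless diagonal factors, with at least one of the latter. All coefficients are bounded.

By freeness, the normalized trace inner product of two such words tends to zero unless their patterns agree. If they agree, it is asymptotically the product of the inner products of corresponding factors. Now take independent $\Omega$ and $\Omega'$, and apply state evolution to all four runs together. The $\xi_l$ have mean zero, so by induction all covariances between the runs of $\Omega$ and those of $\Omega'$ vanish. These two groups are thus independent in the limit, and their traceless diagonal factors are asymptotically orthogonal. It follows that
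\[
\E\|\E_\Omega K_\Omega\|_F^2=\E\tr(K_\Omega K_{\Omega'}^T)=o(N).
\]
So $A$ is within $o(\sqrt N)$ of $\E_\Omega g_\Omega(W)$, and Eq.~(\ref{proj}) identifies the coefficients of that polynomial. This proves Eq.~(\ref{cov}), and with it the upper bound in Eq.~(\ref{main}).

We turn to the lower bound, reusing the auxiliary symbols. Fix a small constant $\kappa$ and a much smaller $\eps$. Put $\theta=1-\eps$, $\tau=1-\theta^2\in[\eps,2\eps]$, and
\begin{equation}
f(x)=\frac{\kappa\eps^6}{(2-x)^2+\eps^4},\qquad G=(W-2-i\eps^2)^{-1}.
\end{equation}
Then $0\le f\le\kappa\eps^2$, $f(W)=\kappa\eps^4\im G$, and $\|G\|\le\eps^{-2}$. The limit $\bar G$ of $G_{ii}$ obeys $|\bar G|\le1$ and $\im\bar G\le C\eps$. Choose a smooth odd cutoff $\phi$ with $\phi(x)=x$ for $|x|\le\eps/4$, and with $|\phi|\le\eps/2$, $0\le\phi'\le1$ and $|\phi''|\le C/\eps$. Given an unbiased instance $J$, draw independent signs $J'_{ij}$ with means
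\begin{equation}
\theta J_{ij}-w_{ij},\qquad w_{ij}=\phi\big(\sqrt N f(W)_{ij}\big).
\label{resample}
\end{equation}
Call the resulting ensemble $Q$. {\it We will show that, for a suitable absolute $\kappa$ and all small $\eps$,}
\begin{equation}
\E_QM/N\le e_*-c\,\eps^{5/2}+o(1).
\label{goal}
\end{equation}

This implies the lower bound. By (i), we have $f(W)_{ii}\le C\kappa\eps^5$, and so
\begin{equation}
\sum_jw_{ij}^2\le N[f(W)^2]_{ii}\le C\kappa^2\eps^7N\qquad\text{for all }i.
\label{rows}
\end{equation}
With $w=0$, the instance $J'$ would be unbiased. Given $J$, the log-likelihood ratio against that choice is a sum of independent bounded terms. Its mean is at most $\sum_ew_e^2/\tau\le C\eps^6N^2$, and its standard deviation is $O(N)$. Hence $\Pb(\mathcal E)\ge e^{-C\eps^6N^2}[Q(\mathcal E)-o(1)]$ for every event $\mathcal E$.

Choose $\eps$ so that $c\,\eps^{5/2}=3\delta$ in Eq.~(\ref{goal}). As $M\ge0$, Markov's inequality gives $Q[M\le N(e_*-\delta)]\ge\delta/e_*$. This proves the lower bound for all $\delta$ below an absolute constant. For larger $\delta$, the antiferromagnet alone suffices, since it has $M\le\sqrt N/2$ and probability at least $2^{-N^2/2}$.

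The first step toward Eq.~(\ref{goal}) is to remove the cutoff. Let $h(x)=x-\phi(x)$ and
\[
\Xi_\sigma=N^{-1/2}\sum_{i\ne j}\sigma_i\sigma_j\,h\big(\sqrt Nf(W)_{ij}\big).
\]
Given $J$, the mean of the new Hamiltonian is $\theta H(\sigma)-\frac12\sigma^Tf(W)\sigma+\frac12\tr f(W)+\frac12\Xi_\sigma$. We claim that
\begin{equation}
\E\max_\sigma\Xi_\sigma\le C\kappa^2\eps^{5/2}N+o(N).
\label{cut}
\end{equation}
By gauge invariance, all $\Xi_\sigma$ have the law of $\Xi=\Xi_{(1,\dots,1)}$. Their average over $\sigma$ vanishes, so $\E\Xi=0$. Let a superscript $e$ indicate that the bond $e=\{i,j\}$ is reversed. The Bobkov-G\"otze inequality~\cite{BG} states that
\begin{equation}
\E e^{\lambda\Xi}\le\E e^{C\lambda^2\Gamma},\qquad\Gamma=\sum_e(\Xi^e-\Xi)^2 .
\label{bg}
\end{equation}

To bound $\Gamma$, write $\Delta=W^e-W$. Then $G^e-G=-GTG$, where $T=\Delta-\Delta G^e\Delta$ is supported on $\{i,j\}^2$. For large $N$, we have $|T_{ij}|\le3/\sqrt N$ and $|T_{ii}|\le4(1+|G_{jj}|)/N$. Let $\Psi$ have zero diagonal and off-diagonal entries $h'(\sqrt Nf(W)_{ab})$. Since $h'$ vanishes on $[-\eps/4,\eps/4]$, it obeys $\|\Psi\|_F^2\le16N\eps^{-2}\|f(W)\|_F^2$. Taylor's formula gives
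\[
|\Xi^e-\Xi|\le\kappa\eps^4|\tr(G\Psi G\,T)|+C\kappa^2\eps^7\sqrt N\,\|GTG\|_F^2 .
\]
In the first term we use $\|G\Psi G\|_F\le\eps^{-4}\|\Psi\|_F$. In the second, the identity $\sum_a|G_{ai}|^2=\eps^{-2}\im G_{ii}$ gives $\|GTG\|_F^2\le C\eps^{-4}N^{-1}\im G_{ii}\im G_{jj}+O(N^{-2})$. Squaring and summing over $e$, we find
\[
\Gamma\le\frac{C\kappa^2}{\eps^2}\|f(W)\|_F^2\Big(1+\frac1N\sum_i|G_{ii}|^2\Big)+\frac{C\kappa^4\eps^6}N\Big[\sum_i(\im G_{ii})^2\Big]^2+o(1).
\]

For every instance this is $O(N)$, with a constant that depends on $\eps$. On the event $N^{-1}\sum_i|G_{ii}-\bar G|^2\le\eps^2$, we have $\|f(W)\|_F^2\le C\kappa^2\eps^7N$, and hence $\Gamma\le C\kappa^4\eps^5N$. Since $G$ is an $\eps^{-4}$-Lipschitz function of $W$ in Frobenius norm, (i) and (ii) show that this event fails with probability exponentially small in $N^2$. Equation~(\ref{bg}) with $\lambda=\kappa^{-2}\eps^{-5/2}$ thus gives $\E e^{\lambda\Xi}\le e^{CN}$. Now Eq.~(\ref{cut}) follows from $\E\max_\sigma\Xi_\sigma\le\lambda^{-1}\ln(2^N\E e^{\lambda\Xi})$.

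Next we simplify the fluctuating part of $J'$. Given $J$, the variance of $J'_e$ is at most $\tau+2|w_e|$. By (iii), we may make the fluctuations Gaussian at a cost $o(N)$. Raising their variances to this bound can only raise the mean maximum.

Two states that differ on $k$ sites differ on the $k(N-k)$ bonds of a cut. By Eq.~(\ref{rows}), the sum of $|w_e|$ over that cut is at most $C\eps^{7/2}N\min(k,N-k)\le C\eps^{7/2}k(N-k)$. The Sudakov-Fernique inequality therefore allows us to use the uniform variance $\tau+C\eps^{7/2}$, whose square root is at most $\sqrt\tau+C\eps^3$. Let $H'$ be an independent Gaussian SK Hamiltonian with covariance $NR^2/2$, where $R=\sigma\cdot\sigma'/N$. We have shown that
\begin{equation}
\E_QM\le\E\max_\sigma\left[\theta H-\tfrac12\sigma^Tf(W)\sigma+\sqrt\tau H'\right]+C(\kappa^2\eps^{5/2}+\eps^3)N+o(N).
\label{reduced}
\end{equation}

We now apply Guerra's bound~\cite{Guerra} to the small term $\sqrt\tau H'$ alone. Let $\tilde\gamma$ be a nondecreasing step function that vanishes exactly on $[0,r)$. Its Ruelle cascade~\cite{Ruelle} has leaves $\alpha$, overlaps $q_{\alpha\alpha'}\in[r,1]$ with $q_{\alpha\alpha}=1$, and logarithmic weights $\eta_\alpha$. We normalize these by $\E\max_\alpha\eta_\alpha=0$. Attach to the leaves Gaussian fields $z_\alpha\in\mathbb R^N$, with covariance $q_{\alpha\alpha'}-r$ in each coordinate.

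We use the basic property of the cascade. If $X_\alpha$ is a function of independent increments along the branch to $\alpha$, then $\max_\alpha(\eta_\alpha+X_\alpha)$ has the law of the Gumbel variable $\max_\alpha\eta_\alpha$, shifted by a constant. That constant is obtained by applying $\tilde\gamma^{-1}\ln\E\exp(\tilde\gamma\,\cdot)$ to $X$ level by level.

Let $z$ be a further standard Gaussian vector, and let $I=\frac12\int q\tilde\gamma\,dq$. For any function $F(\sigma)$ and any $s,t,u\ge0$,
\begin{multline}
\E\max_{\sigma,\alpha}\left[F+\sqrt uH'+(\sqrt s\,z+\sqrt t\,z_\alpha)\cdot\sigma+\eta_\alpha\right]\\
\le\E\max_{\sigma,\alpha}\left[F+(\sqrt{s+ur}\,z+\sqrt{t+u}\,z_\alpha)\cdot\sigma+\eta_\alpha\right]-uNI .
\label{guerra}
\end{multline}
To see this, add on the left an independent Gaussian process in $\alpha$ with covariance $uNq_{\alpha\alpha'}^2/2$. This raises the left side by $uNI$. The covariance on the left then exceeds that on the right by $uN(R-q_{\alpha\alpha'})^2/2$, which vanishes on the diagonal. Slepian's inequality gives Eq.~(\ref{guerra}).

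Put $\Upsilon(\sigma)=\max_\alpha(\eta_\alpha+\sqrt\tau z_\alpha\cdot\sigma)$. With $s=t=0$ and $u=\tau$, Eq.~(\ref{guerra}) replaces $\sqrt\tau H'$ in Eq.~(\ref{reduced}) by $\sqrt{\tau r}\,z\cdot\sigma+\Upsilon(\sigma)-\tau NI$. The field $z$ lets us linearize the term containing $f$. Since $f\ge0$, for any polynomial $g$ and $y=g(W)z$ we have
\[
-\tfrac12\sigma^Tf(W)\sigma\le-\sigma^Tf(W)y+\tfrac12y^Tf(W)y .
\]
With $p=\sqrt{\tau r}-fg$, the mean maximum in Eq.~(\ref{reduced}) is therefore at most
\begin{equation}
\E\max_\sigma\left[\theta H+\sigma^Tp(W)z+\Upsilon\right]+\frac N2\int fg^2d\rho-\tau NI+o(N).
\label{linear}
\end{equation}

The last ingredient compares the correlated field $p(W)z$ with uncorrelated ones. Define
\[
\mathcal L(s)=N^{-1}\E_{H',z}\max_\sigma\left[\theta H'+\sqrt s\,z\cdot\sigma+\Upsilon\right],\qquad
\mathcal L^*=\sup_{0\le s\le\tau}\left[\mathcal L(s)-\frac s2\right],
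\]
and $D(x)=1+\theta^2-\theta x$. {\it For bounded continuous or polynomially growing continuous $p$, uniformly over all fixed functions $\Upsilon$,}
\begin{equation}
\frac1N\E\max_\sigma\left[\theta H+\sigma^Tp(W)z+\Upsilon\right]\le\mathcal L^*+\frac12\int\frac{p^2}D\,d\rho+o(1).
\label{compare}
\end{equation}
By uniform approximation on $[-3,3]$, it suffices to treat a polynomial $p=\sum_{a\le d}c_ax^a=\sum_{i\ge1}p_iU_{i-1}$. We may also assume $\max\Upsilon=0$.

We first show that $W$ may be taken Gaussian. Let $\ell=\ln N$ and $v_0=z$, and let $v_1,\dots,v_d$ range over the grid of spacing $1/N$ in $[-\ell,\ell]^N$. Consider
\[
\Theta=\max_{\sigma,v}\Big[\theta H+\Upsilon+\sum_{a=0}^dc_a\,\sigma\cdot v_a-N^{1/20}\sum_{a=1}^d\|Wv_{a-1}-v_a\|_1\Big].
\]
For either bond distribution, $\|W\|\le3$ and $\|W^az\|_\infty\le\ell$ for all $a\le d$, except with superpolynomially small probability. Rounding the vectors $W^az$ to the grid then incurs a penalty $O(N^{1/20})$. Conversely, the penalty at a maximizer is $O(N\ell)$. There the errors $\nu_a=v_a-W^az$ obey
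\[
\|\nu_a\|_2^2\le2\ell\|\nu_a\|_1\le O(\ell^2N^{19/20})+6\ell\sqrt N\|\nu_{a-1}\|_2 .
\]
By induction, each $\|\nu_a\|_2/\sqrt N$ decays as a power of $N$. Hence $\Theta$ is within $o(N)$ of the maximum in Eq.~(\ref{compare}). Since $-\|\cdot\|_1$ is a minimum over sign vectors, Eq.~(\ref{lind}) applies to $\Theta$ at fixed $z$. With $K=O(\ell N^{1/20})$ and $\beta=N^{1/20}$, its error is $o(N)$. Adding a Gaussian diagonal also costs $o(N)$, so we may take $W$ from the Gaussian orthogonal ensemble (GOE).

Now let $\hat v_1,\hat v_2,\dots$ be the orthonormal vectors obtained by Gram-Schmidt from $z,Wz,\dots$. For fixed $k$, the tridiagonal reduction of the GOE~\cite{Trotter} gives three facts. The frame $(\hat v_1,\dots,\hat v_k)$ is uniformly distributed. It obeys $W\hat v_i=\hat v_{i-1}+\hat v_{i+1}+o(1)$, with $\hat v_0=0$. Given the frame, $PWP$ has the law of $P\tilde WP$, where $P$ projects onto the complement of the frame and $\tilde W$ is an independent GOE matrix.

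With $x_i=x_i(\sigma)=\sigma\cdot\hat v_i/\sqrt N$ and $k>d$, the bracket in Eq.~(\ref{compare}), divided by $N$, is
\begin{equation}
h_k(\sigma)+\theta\sum_{i\le k}x_ix_{i+1}+\sum_ip_ix_i+o(1),\qquad
h_k=\frac{\theta\,\sigma^TPWP\sigma}{2N}+\frac\Upsilon N .
\label{krylov}
\end{equation}
Let $x(\sigma)=(x_1,\dots,x_k)$ and $\Lambda=4+(\sum_ip_i^2)^{1/2}$. For $x$ in the unit ball of $\mathbb R^k$, set
\[
T_k(x)=\max_\sigma\left[h_k(\sigma)-\Lambda|x(\sigma)-x|\right].
\]
Every $\Lambda$-Lipschitz function $F$ on the ball satisfies $\max_\sigma[h_k+F(x(\sigma))]=\max_x[T_k(x)+F(x)]$.

Rotating the frame within its span preserves both its law and $P$. Hence $\E T_k(x)=t_k(|x|)$ {\it depends only on the length of $x$}. Moreover, $T_k(x)$ is Lipschitz in $x$, in $\tilde W$, and, when $\|\tilde W\|\le3$, in the frame. The constants do not depend on $N$ or $\Upsilon$. Concentration of the Gaussian and Haar measures~\cite{AGZ} gives $\E\sup_x|T_k(x)-t_k(|x|)|=o(1)$.

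Apply this first to the constant $p=\sqrt s$, with $s=\tau\varrho^2$ and $0\le\varrho\le1$. Bound the term $\theta x_kx_{k+1}$ in Eq.~(\ref{krylov}) below by $-|x_k|$. Then choose $x$ of length $\varrho$ with $x_i\propto\theta^i$. Up to errors that vanish as $k\to\infty$, we have $\theta\sum_{i<k} x_ix_{i+1}=\theta^2\varrho^2$ and $\sqrt s\,x_1=\tau\varrho^2$. Thus $\mathcal L(s)\ge t_k(\varrho)+\varrho^2$, and so
\begin{equation}
t_k(\varrho)\le\mathcal L^*-\tfrac12(1+\theta^2)\varrho^2,
\label{band}
\end{equation}
both up to errors that vanish uniformly as $N\to\infty$ and then $k\to\infty$.

For general $p$, take a large $k_0$. Every $\sigma$ has an index $k\in[k_0,2k_0)$ with $|x_k|\le k_0^{-1/2}$, and for that index we may drop $x_kx_{k+1}$ from Eq.~(\ref{krylov}). By Eq.~(\ref{band}), up to errors that vanish as $N\to\infty$ and then $k_0\to\infty$, the left side of Eq.~(\ref{compare}) is at most
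\[
\mathcal L^*+\sup_x\Big[\sum_ip_ix_i+\theta\sum_ix_ix_{i+1}-\frac{1+\theta^2}2\sum_ix_i^2\Big].
\]
Here the supremum runs over square-summable sequences. In terms of $\hat x=\sum_ix_iU_{i-1}$, the bracket is $\int(p\hat x-\frac12D\hat x^2)\,d\rho\le\frac12\int p^2D^{-1}d\rho$. This proves Eq.~(\ref{compare}).

We can now assemble the bound. By the basic property of the cascade, the variance of $N\mathcal L(s)$ over $\Upsilon$ is at most that of $\max_\alpha\eta_\alpha$, which does not depend on $N$. Since $\mathcal L$ is Lipschitz in $\sqrt s$, the supremum in $\mathcal L^*$ commutes with the average over $\Upsilon$, up to $o(1)$. A second use of Eq.~(\ref{guerra}), with $F=0$, $t=\tau$ and $u=\theta^2$, decouples the spins. It gives
\[
\E\mathcal L(s)\le\tilde\psi(s+\theta^2r)-\theta^2I,
\]
where $\tilde\psi$ is defined like $\psi$, but from $\tilde\gamma$. After $N\to\infty$, let $\tilde\gamma\to\gamma$ in $L^1[r,1)$. Then $\tilde\psi\to\psi$ uniformly~\cite{Chen}, and Eq.~(\ref{psi}) gives in this limit
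\[
\E\mathcal L^*-\tau I\le e_*-\frac{\tau r}2+C(r^5+\eps r^3).
\]

In Eq.~(\ref{linear}), let $g$ approach $\sqrt{\tau r}/(D+f)$ on $[-2,2]$. Then $p^2/D+fg^2\to\tau r/(D+f)$. Also $\int d\rho/D=1$, because $1/D=\sum_k\theta^kU_k$. Equations~(\ref{reduced}), (\ref{linear}) and (\ref{compare}) combine to
\begin{equation}
\limsup_{N\to\infty}\frac{\E_QM}N\le e_*-\frac{\tau r}2\int\frac{f\,d\rho}{D(D+f)}+C\left(r^5+\eps r^3+\kappa^2\eps^{5/2}+\eps^3\right).
\end{equation}
The interval $[2-\eps^2,2]$ has $\rho$-measure at least $c\eps^3$. On it, $D=\eps^2+\theta(2-x)\le2\eps^2$ and $f\ge\kappa\eps^2/2$. The negative term is therefore at least $c\kappa\eps^2r$ in size. Choose $r=\kappa^{3/4}\eps^{1/2}$. The gain is then $c\kappa^{7/4}\eps^{5/2}$, while the errors are at most $C(\kappa^2\eps^{5/2}+\eps^3)$. Taking first $\kappa$ and then $\eps$ small proves Eq.~(\ref{goal}), and completes the proof of Eq.~(\ref{main}).

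For Gaussian bonds, only small changes are needed. In the upper bound, Gaussian isoperimetry replaces (ii). The coupling becomes Talagrand's sequential one~\cite{Tal}, for which $\sum_e\E(J'_e-J_e)^2\le2\mathcal K(Q)$. This controls both $d_e$ and $\E J_eJ'_e$. It yields Eq.~(\ref{stable}) whenever $\mathcal K(Q)\le N^2$, which is the only case needed. In the lower bound, take $J'_{ij}$ Gaussian with mean $\theta J_{ij}-\sqrt Nf(W)_{ij}$ and variance $\tau$. No cutoff is required, the likelihood ratio obeys the same bound, and Eq.~(\ref{reduced}) is immediate.

Finally, we derive Eq.~(\ref{second}). Let $\varphi(\lambda)=\lambda^{-1}\ln\E e^{\lambda M}$, with $\varphi(0)=\E M$. For Gaussian bonds and small $\lambda\ge0$, Theorem~1.2 and the fifth-order estimate of Ref.~\cite{AL} give
\begin{equation}
cN\lambda^5-CN^{3/4}\le\varphi(\lambda)-Ne_*\le CN\lambda^5+CN^{3/4},
\label{mgf}
\end{equation}
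even with $N^{1/2}$ in place of $N^{3/4}$. To transfer this to $\pm J$ bonds, soften $M$ at inverse temperature $\beta\ge1$. The fourth derivative of $e^{\lambda M}$ in one bond is then at most $C\lambda\beta^3N^{-2}e^{\lambda M}$. Moving that bond by $x$ changes $e^{\lambda M}$ by a factor of at most $e^{|x|/\sqrt N}$. The first three moments of the two bond distributions agree, so each replacement multiplies $\E e^{\lambda M}$ by $1+O(\lambda\beta^3N^{-2})$. The total change in $\varphi$ is $O(N/\beta+\beta^3)$, which is $O(N^{3/4})$ for $\beta=N^{1/4}$. Thus Eq.~(\ref{mgf}) holds for $\pm J$ bonds. The Markov and Paley-Zygmund inequalities for $e^{\lambda M}$, with $\lambda$ of order $\delta^{1/5}$, give the tail bounds in Eq.~(\ref{second}).

For the variance, Ref.~\cite{AL} uses the convexity of $\varphi$, a Gaussian theorem~\cite{WKChen}. We need a discrete substitute. Let $M_e$ be half the difference between the values of $M$ at $J_e=1$ and at $J_e=-1$. Let $d_e$ be the mean of $M_e$ given the earlier bonds. Then $\Var M=\sum_e\E d_e^2$ and $|d_e|\le N^{-1/2}$. For a maximizing state $\sigma$ and $e=\{i,j\}$, convexity of $M$ gives $\sigma_i\sigma_j/\sqrt N=M_e+J_e\pi_e$ with $\pi_e\ge0$. Multiplying by $J_e$ and summing shows that $\sum_e\E\pi_e=\E M$.

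Form $J'$ by resetting each $J_e$ to $\operatorname{sgn}d_e$ with probability $\lambda|d_e|$. The law of $J'$ has relative entropy $\mathcal K\le(\ln2)\lambda^2\Var M$. Using $\sigma$ as a trial state for $J'$, we get
\[
\E M(J')-\E M\ge\lambda\sum_e\E(M_e+J_e\pi_e)(d_e-|d_e|J_e)\ge\lambda\Var M-\frac{2\lambda\,\E M}{\sqrt N}.
\]
The Gibbs variational principle, $\varphi(\lambda)\ge\E M(J')-\mathcal K/\lambda$, now gives $\Var M\le C[\varphi(\lambda)-\varphi(0)]/\lambda+C\sqrt N$. Equation~(\ref{mgf}) with $\lambda=N^{-1/20}$ yields $\Var M\le CN^{4/5}$.

This variance bound excludes the width obtained in Ref.~\cite{BK}. The two tails exclude Eq.~(\ref{gumbel}) as a description of $n_B(N)$ at fixed $\delta$, however its center, its scale and $m$ depend on $N$. For that density, the center would have to approach $-e_*$, and minus the logarithm of a small tail probability is comparable to $m(e^x-1-x)$. If the value of $x$ that corresponds to a deviation $\delta$ stays bounded, the two tails have comparable logarithms, as they do for a Gaussian. In truth these differ by a factor of order $N$. If that value is unbounded, so is the ratio of the logarithms at $2\delta$ and at $\delta$, contrary to Eq.~(\ref{main}). Our bounds do not determine the limiting shape of the distribution within a few standard deviations of its mean, nor the sharp constant in Eq.~(\ref{main}). Both tail exponents do become of order one at the same point, $\delta\sim N^{-5/6}$, which is the predicted width of that central region~\cite{PR1,PR2}.

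\end{document}
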